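\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\noindent{\it Proof.}}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}

\begin{document}

\title{Well-posedness at Droplets and Finite-Time Rupture\\
for the Wasserstein Gradient Flow of the Dirichlet Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Wasserstein gradient flow of the Dirichlet energy on the circle is the thin-film equation $u_t+(uu_{xxx})_x=0$. It is known to be well-posed while the density stays positive. We extend short time well-posedness to finite unions of smooth droplets, with uniqueness among all weak solutions of zero contact angle and finite dissipation. We then show that positivity can be lost: for an open set of positive data, every such solution develops dry intervals in finite time. Rupturing data accumulate in $H^1$ at every density that has a zero.

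\medskip\noindent{\bf Keywords:} Wasserstein gradient flows; thin-film equation; Hele-Shaw flow; well-posedness; relative energy; finite-time rupture.
\end{abstract}

AMS subject classification: 35K65, 35K30, 35B44, 35R35, 76A20.

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{TF}
u_t+(uu_{xxx})_x=0\qquad\text{on }S^1=\R/\Z ,
\end{equation}
which is the gradient flow of $E(u)=\frac12\int u_x^2\,dx$ in the Wasserstein metric, and also the lubrication model of a thin neck of fluid in a Hele-Shaw cell. We first review what is known and then describe the results.

\subsection{Historical background}

Kamalinejad \cite{K} introduced restricted $\lambda$-convexity and proved that $E$ has this property at positive densities. He deduced that the flow starting from a positive $H^1$ density exists and is unique as long as it stays positive \cite[Theorems 2.4 and 3.6]{K}. His modulus of convexity depends on a positive lower bound for $u$. This leaves two questions. Is the flow well-posed at data with vacuum? And does a positive solution stay positive, so that the local theorem is in fact global?

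Both questions have been studied for the family $u_t+(u^nu_{xxx})_x=0$. Nonnegative weak solutions exist for all time \cite{BF,BBD,BP}. They are not unique in general, and Beretta, Bertsch and Dal Passo \cite{BBD} asked whether the zero contact angle condition, $u(\cdot,t)\in C^1$ for almost every $t$, selects a unique one. For $n=1$, classical solutions with free boundaries have been constructed near stationary and self-similar profiles, with uniqueness in the spaces used for the construction \cite{GKO,John,Seis}. Taranets and Chugunova \cite{TC} recently proved uniqueness for general $n$ when both solutions satisfy structural conditions at their contact points.

Positivity is preserved for $n\ge7/2$ \cite{BBDK,BBD}. For $n=1$, the question of finite-time rupture was raised by Constantin et al.\ \cite{CDG}, and rupture without forcing was observed numerically by Almgren, Bertozzi and Brenner \cite{ABB}. Constantin, Elgindi, Nguyen and Vicol \cite{CENV} proved pinch-off in finite \emph{or infinite} time under pressure boundary conditions. The closest result to ours is due to Hilder and Jansen \cite{HJ}, who proved touchdown at one point in finite time, for a class of even periodic data, when $0<n<1$. Their argument uses a separation of two length scales which coincide at $n=1$. To our knowledge the case $n=1$, that is, equation \eqref{TF}, has remained open.

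\subsection{Summary of the results and outline of the paper}

By a \emph{solution} we mean any weak solution with zero contact angle and finite dissipation (Definition \ref{def:sol}). We prove the following.

\begin{itemize}
\item If the initial datum is a finite union of separated smooth droplets, of any size and shape, then for a short time the solution exists, is unique, and is stable in $H^1$ (Theorem \ref{thm:wp}). No structure is assumed on the competing solution. For these data this answers the question of \cite{BBD} locally in time.
\item If the initial datum is $H^1$-close, on a neighbourhood of its support, to a droplet whose two edges recede, then every solution detaches: after a short time it coincides there with a classical droplet bordered by two dry intervals (Theorem \ref{thm:rupture}). In particular, the positive datum
\begin{equation}\label{example}
u_0(x)=\varepsilon+(1-16x^2)_+^2\,(2-16x^2),\qquad |x|\le\tfrac12,
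\end{equation}
ruptures in finite time for every small $\varepsilon>0$. So do all data near it, including smooth ones. Thus the theorem of \cite{K} cannot be made global by propagating positivity.
\item The time for which positive solutions stay positive is bounded below near a density $g\in H^1$ if and only if $g>0$. Rupturing data are dense in the Wasserstein space (Corollary \ref{cor:sharp}).
\end{itemize}

Section 2 collects estimates valid for all solutions. In Section 3 we construct droplet solutions and compare an arbitrary solution with them by means of a relative energy. Section 4 proves rupture.

The rupture proof does not use a profile of the singularity. Suppose that $u$ is within $\mu$ of a receding droplet in relative energy. The error consists of a perturbation of the droplet and a thin film outside it. The perturbation becomes smooth, and can be absorbed by choosing a new droplet. The film is left behind, because the force that the droplet exerts on it is much smaller than $\mu$. After waiting a small power of $\mu$ we therefore find a droplet which approximates $u$, on a slightly smaller interval, within $\mu^{1+\theta/2}$ for a fixed $\theta>0$. The waiting times are summable, so the error vanishes in finite time. This way of iterating is in the spirit of improvement-of-flatness and Nash--Moser arguments.

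\section{Solutions with zero contact angle}

\subsection{The class of solutions}

For $u\ge0$ we define the \textbf{velocity} and the \textbf{stress} on $\{u>0\}$ by
\[
v=u_{xxx},\qquad \sigma=uu_{xx}-\tfrac12u_x^2 .
\]
These, and all expressions containing $u_{xx}$ or negative powers of $u$, are set to zero on $\{u=0\}$. A function $u:S^1\to[0,\infty)$ is \textbf{admissible} if $u\in C^1(S^1)\cap H^3_{loc}(\{u>0\})$ and $\int uv^2<\infty$.

\begin{definition}[Solutions.]\label{def:sol}
A solution of \eqref{TF} on $[0,T]$ is a continuous function $u\in L^\infty(0,T;H^1(S^1))$ such that $u(t)$ is admissible for almost every $t$, $\int_0^T\!\int uv^2<\infty$, and $u_t+(uv)_x=0$ in distributions.
\end{definition}

Global solutions exist for every nonnegative $u_0\in H^1$ \cite{BBD,BP}. The class contains the positive classical solutions, and hence the flows of \cite{K}. We do not normalize the mass, since $a\,u(x,at)$ is a solution whenever $u$ is. As $uv\in L^2$, the continuity equation may be tested with Lipschitz functions.

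\begin{lemma}[The stress.]\label{lem:stress}
If $u$ is admissible, then $\sigma\in H^1(S^1)$, $\sigma_x=uv$ and $\sigma=\frac12(u^2)_{xx}-\frac32u_x^2$. Consequently, for $\phi\in C^3(S^1)$,
\begin{equation}\label{B}
\int\phi\,uv=B_\phi(u,u),\qquad B_\phi(f,g):=\int\tfrac32\phi_xf_xg_x-\tfrac12\phi_{xxx}fg .
\end{equation}
\end{lemma}

\begin{proof}
On a component $(a,b)$ of $\{u>0\}$ we have $\sigma_x=uv\in L^2$, so $\sigma(a+)$ exists. Since $u(a)=u_x(a)=0$, a nonzero limit would give $u_{xx}$ a fixed sign and $|u_{xx}|\ge c/(x-a)$ near $a$. This contradicts $u\in C^1$. The same holds at $b$. Thus $\sigma$ and $uu_x$ vanish at the ends of every component, and the identities $\sigma_x=uv$ and $(uu_x)_x=\sigma+\frac32u_x^2$ extend to $S^1$.
\end{proof}

\subsection{Energy estimates}

Inequality \eqref{bernis1} below is due to Bernis \cite{Bernis}, who also introduced its use in local energy estimates. We include a proof in the form that we need.

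\begin{lemma}[Bernis inequalities.]\label{lem:bernis}
Let $u$ be admissible, let $\zeta\ge0$ be smooth, and put $\cB=\int(\zeta^6uv^2+\zeta_x^6u^3)$. Then
\begin{align}
\int\zeta^6\Big(\frac{u_x^2u_{xx}^2}{u}+\frac{u_x^6}{u^3}\Big)&\le C\cB,\label{bernis1}\\
\int\zeta^4uu_{xx}^2&\le C\cB^{2/3}\Big(\int_{\{\zeta>0\}}u^3\Big)^{1/3}.\label{bernis2}
\end{align}
\end{lemma}

\begin{proof}
On $\{u>0\}$ put $\alpha=u^{-1/2}u_xu_{xx}$, $\beta=u^{-3/2}u_x^3$, $\gamma=u^{1/2}v$, and
\[
\Phi=\frac{u_x^3u_{xx}}u-\frac{u_x^5}{4u^2}=u^{1/2}|\beta|^{2/3}\big(\alpha-\tfrac14\beta\big).
\]
Then $\Phi_x=\beta\gamma+3\alpha^2-\frac94\alpha\beta+\frac12\beta^2$, and the quadratic form in $(\alpha,\beta)$ is positive definite. By Young's inequality,
\begin{equation}\label{Phi}
(\zeta^6\Phi)_x\ge c\,\zeta^6(\alpha^2+\beta^2)-C(\zeta^6\gamma^2+\zeta_x^6u^3).
\end{equation}
If $u>0$ everywhere, integration gives \eqref{bernis1}. Otherwise let $(a,b)$ be a component of $\{u>0\}$. We claim that $\Phi\ge0$ at points arbitrarily close to $a$. If not, then $u_x>0$ and $uu_{xx}<u_x^2/4$ near $a$, so $(u^{3/4})_x$ is positive and decreasing there. On the other hand, Lemma \ref{lem:stress} gives
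\[
\tfrac14u_x^2<-\sigma\le C\big((x-a)u\big)^{1/2},
\]
so $(u^{3/4})_x\to0$ at $a$, a contradiction. By reflection, $\Phi\le0$ at points arbitrarily close to $b$. Integrating \eqref{Phi} between such points and summing over the components proves \eqref{bernis1}.

The function $uu_xu_{xx}=u_x(\sigma+\frac12u_x^2)$ vanishes at the ends of each component. Integrating $(\zeta^4uu_xu_{xx})_x$ gives
\[
\int\zeta^4uu_{xx}^2\le\int\Big(\zeta^3(|\alpha|+|\gamma|)\,\zeta|\beta|^{1/3}+4\zeta^3|\alpha|\,|\zeta_x|u^{1/2}\Big)u .
\]
H\"older's inequality with exponents $2,6,3$ yields \eqref{bernis2}.
\end{proof}

\begin{lemma}[Local energy identity.]\label{lem:energy}
Let $u$ be a solution and $\chi\in C^\infty(S^1)$. Then $\int\chi u_x^2$ is absolutely continuous on $[0,T]$, and
\[
\frac d{dt}\,\frac12\int\chi u_x^2=-\int\chi uv^2-\int(2\chi_xu_{xx}+\chi_{xx}u_x)\,uv .
\]
\end{lemma}

\begin{proof}
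Let $G$ be smooth, with $G=0$ on $[0,1]$, $0\le G'\le1$, and $G'=1$ on $[2,\infty)$. Put $G_\delta(s)=\delta G(s/\delta)$ and $g=G_\delta(u)$. Lemma \ref{lem:bernis} with $\zeta=1$ shows that $\alpha,\beta,\gamma$ and $u^{1/2}u_{xx}$ are square integrable in space and time. Hence $g\in L^2(0,T;H^3)$. Also $g_t=G_\delta'(u)u_t\in L^2(0,T;H^{-1})$. Therefore $g\in C([0,T];H^1)$ and
\[
\frac d{dt}\,\frac12\int\chi g_x^2=-\int uv\,\big(G_\delta'(u)(\chi g_x)_x\big)_x .
\]
The last integrand equals $G_\delta'(u)^2\,uv\,(\chi u_x)_{xx}$, up to an error bounded by
\[
C\,\mathbf 1_{\{\delta\le u\le2\delta\}}\,|\gamma|\big(|\alpha|+|\beta|+u^{1/2}|\beta|^{2/3}\big).
\]
Integrate in time and let $\delta\to0$, using dominated convergence.
\end{proof}

In particular, if $\|u_0\|_{H^1}\le K$, then $\sup_t\|u\|_{H^1}$, $\sup u$ and $\iint uv^2$ are bounded in terms of $K$. The next lemma shows that in a thin layer the terms produced by a cutoff are of higher order.

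\begin{lemma}[Thin layers.]\label{lem:thin}
Let $0<\ell\le1$ and $0<t_2-t_1\le1$. Let $J(t)$ be a continuously varying interval of length at least $2\ell$, and let $J'(t)$ consist of its points at distance at least $\ell$ from its ends. Suppose that a solution satisfies
\begin{equation}\label{thin}
\sup_{t_1\le t\le t_2}\int_{J}(u+u_x^2)\le\mu,\qquad\int_{t_1}^{t_2}\!\!\int_Juv^2\le\mu .
\end{equation}
Then, with $C$ depending only on an upper bound for $\mu$,
\[
\int_{t_1}^{t_2}\!\!\int_{J'}Q\le C\ell^{-7}(t_2-t_1)^{1/6}\mu^{7/6},\qquad Q:=u^2+u_x^2+u|u_xv|+u|u_{xx}v| .
\]
\end{lemma}

\begin{proof}
We have $h:=\sup_Ju\le C\ell^{-1}\mu^{1/2}$ and $\int_Ju^3\le h^2\mu$. Use Lemma \ref{lem:bernis} with $\zeta$ supported in $J$, $\zeta=1$ on $J'$ and $|\zeta_x|\le C/\ell$. Then $\int\cB\,dt\le C\ell^{-8}\mu$. The integrals over $J'$ of the four terms of $Q$ are bounded, in order, by constant multiples of
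\[
h\mu,\qquad \cB^{1/3}(h^{1/2}\mu)^{2/3},\qquad (h\mu)^{1/2}\Big(\int_Juv^2\Big)^{1/2},\qquad \cB^{5/6}(h^2\mu)^{1/6}.
\]
For the second we used $\int u_x^2\le(\int u_x^6/u^3)^{1/3}(\int u^{3/2})^{2/3}$. H\"older's inequality in time finishes the proof.
\end{proof}

\section{Well-posedness at droplets}

\begin{definition}[Droplets.]
A smooth droplet is a function $U_0\ge0$ on $S^1$ whose positivity set is an interval $I=(s_-,s_+)$ of length less than $1$, such that $U_0\in C^\infty(\bar I)$ and $U_0=U_0'=0<U_0''$ at $s_\pm$. It is \textbf{receding} if $U_0'''(s_-)>0>U_0'''(s_+)$. Derivatives are taken from inside $I$.
\end{definition}

From now on $u$ is a solution with $\|u_0\|_{H^1}\le K$, and constants $c,C>0$ may depend on $U_0$ and $K$.

\subsection{Droplets in Lagrangian coordinates}

Near the self-similar profile, the linearization of \eqref{TF} is a quadratic polynomial in a degenerate second order operator \cite{MS,Seis}. A suitable choice of Lagrangian label produces the same leading part at any droplet.

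Let $\omega=1-z^2$ on $[-1,1]$ and $\Lambda=1-\omega\partial_z^2+6z\partial_z$. Let $\cH^m$ be the completion of the polynomials in the norm $\|f\|_m=\|\Lambda^{m/2}f\|_{L^2(\omega^2dz)}$. This is the space of zonal functions in $H^m(S^6)$, so it is an algebra for $m\ge4$. The eigenfunctions of $\Lambda$ are Jacobi polynomials, and their $j$-th derivatives are orthogonal with weight $\omega^{2+j}$. This gives
\[
\|f\|_m^2\asymp\sum_{j\le m}\int\omega^{2+j}|f^{(j)}|^2\,dz .
\]
Repeated use of Hardy's inequality $\int\omega^pg^2\le C\int\omega^{p+2}(g^2+g_z^2)$, $p\ge0$, then shows that
\begin{equation}\label{orders}
\|\omega^a\partial_z^bf\|_m\le C\|f\|_{m+\max(b,\,2b-2a)}\qquad\text{for integers }0\le a\le b .
\end{equation}
In particular $\cH^{2j+4}\subset C^j[-1,1]$. We fix $k=24$.

Given a smooth droplet $U_0$, define $X_0:[-1,1]\to\bar I$ by
\[
\int_{s_-}^{X_0(z)}U_0^{-1/4}\,dx=c_0^{-1/4}\int_{-1}^z\omega^{-1/2},
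\]
where $c_0$ is chosen so that $X_0(1)=s_+$. The squares of the two integrals are smooth functions of their upper limits, with nonzero derivative at the left end. The same holds for the complementary integrals at the right end. Hence $X_0$ is a smooth diffeomorphism, and
\[
\rho:=U_0(X_0)X_0'=c_0\,\omega^2(X_0')^5 .
\]
For small $r>0$ let $\cK=\{(X,M):\|X-X_0\|_k\le r,\ \frac12\le M\le2\}$. For $(X,M)\in\cK$ let $U[X,M]$ be the density of the pushforward $X_\#(M\rho\,dz)$, so that $U(X)=M\rho/X'$. It is transported by its own velocity $U_{xxx}$ when
\begin{equation}\label{lag}
X_t=MF(X),\qquad F(X)=(q\partial_z)^3(\rho q),\qquad q=1/X' .
\end{equation}

\begin{lemma}[Droplet solutions.]\label{lem:exist}
There is $C_0$ such that the following holds for small $r$. If $\frac12\le M\le2$ and $\|X_1-X_0\|_k^2+C_0(T-t_1)\le r^2$, then \eqref{lag} has a solution
\[
X\in C([t_1,T];\cH^{k-1})\cap C^1([t_1,T];\cH^{k-5})
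\]
with $X(t_1)=X_1$ and
\begin{equation}\label{growth}
\|X(t)-X_0\|_k^2\le\|X_1-X_0\|_k^2+C_0(t-t_1).
\end{equation}
\end{lemma}

\begin{proof}
Expanding \eqref{lag} gives
\[
F=-q^5\big(\rho X''''+4\rho'X'''+6\rho''X''\big)+q^4\rho'''+\cdots,
\]
where the omitted terms are $\rho'(X'')^2$, $\rho X''X'''$ and $\rho(X'')^3$, multiplied by constants and powers of $q$. Moreover
\[
(\Lambda-1)^2=\omega^2\partial_z^4-16z\omega\,\partial_z^3+(48z^2-14\omega)\partial_z^2+36z\,\partial_z .
\]
It follows that $F(X)+c_0(X_0'/X')^5\Lambda^2X$ is a finite sum of terms $b(z)q^jY$, where $b$ is smooth, $j\in\Z$, and $Y$ is one of
\[
1,\quad X,\quad\omega X'',\quad\omega^2X''',\quad(\omega X'')X'',\quad(\omega X'')(\omega X'''),\quad(\omega X'')^2X'' .
\]
Write $X=X_0+f$ with $\|f\|_k\le r$. By \eqref{orders}, in the algebra $\cH^{k-2}$:
\begin{itemize}
\item $f$, $f'$, $\omega f''$ and $X_0'/X'-1$ are $O(r)$;
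\item $\omega^2f'''$ is $O(\|f\|_{k+1})$;
\item $f''$ and $\omega f'''$ are $O(\|f\|_{k+2})$.
\end{itemize}
In the expansion of $Y$, each occurrence of $f''$ or $\omega f'''$ comes either with a further factor $\omega$ or with a factor $\omega f''$. Therefore
\[
\|F(X)+c_0\Lambda^2f\|_{k-2}\le C\big(1+\|f\|_{k+1}+r\|f\|_{k+2}\big).
\]
Put $y=\|f\|_{k+2}$, so that $\|f\|_{k+1}\le\sqrt{ry}$. For small $r$,
\[
\langle F(X),f\rangle_k\le-c_0y^2+Cy\big(1+\sqrt{ry}+ry\big)\le C_0/4 .
\]
Thus the Galerkin approximations of $f$ by polynomials exist on $[t_1,T]$ and satisfy \eqref{growth}. Their time derivatives are bounded in $\cH^{k-4}$. A subsequence converges in $C([t_1,T];\cH^{k-1})$. Since $F$ is continuous from $\cH^{k-1}$ to $\cH^{k-5}$, the limit solves \eqref{lag}.
\end{proof}

We call $U=U[X(t),M]$ a \textbf{droplet solution}, and write $I(t)=(s_-(t),s_+(t))$ for its positivity set. It is a solution in the sense of Definition \ref{def:sol}. For small $r$ the following properties hold uniformly on $\cK$. The map $X$ is bounded in $C^9$ and $X_t$ is bounded in $C^7$. Also $U\asymp\operatorname{dist}(x,\partial I)^2$ on $I$, and $U_{xx}(s_\pm)\ge c$. If $U_0$ is receding, then
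\begin{equation}\label{recede}
\dot s_-\ge c,\qquad\dot s_+\le-c .
\end{equation}

We extend $U_{xx}$ from $I(t)$ to $S^1$ by its fourth order Taylor polynomials at $s_\pm(t)$, blended with a positive constant near these points. The result is a function $P$, uniformly bounded in $C^4$ in space and in $C^1$ in time, with
\[
P=U_{xx}\ \text{ on }I(t),\qquad P\ge c\ \text{ off }I(t).
\]
We put $V=P_x$. The same construction applies to a finite sum of droplet solutions with separated supports, and then $I(t)$ denotes the union of their positivity sets.

\subsection{Relative energy and local well-posedness}

Put $w=u-U$. For a smooth $\chi:S^1\to[0,1]$ which equals $1$ near $\overline{I(t)}$ at all times considered, define
\begin{equation}\label{Rchi}
R_\chi=\frac12\int\chi w_x^2+\int_{S^1\setminus I}\chi Pu=\frac12\int\chi u_x^2-E(U)+\int P(\chi u-U).
\end{equation}
Relative energies are a standard tool for Korteweg-type systems \cite{GLT}, and the energy relative to the self-similar droplet was used in \cite{CU,MMS}. What matters here is that $P>0$ on the dry set, so that $R_\chi$ controls the mass outside the droplet.

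\begin{lemma}[Relative energy inequality.]\label{lem:rel}
The function $R_\chi$ is absolutely continuous, and
\[
\frac d{dt}R_\chi+\int\chi u(v-V)^2\le CR_\chi+C\int_Iw^2+C\|\chi_x\|_{C^3}\int_{\operatorname{supp}\chi_x}Q .
\]
\end{lemma}

\begin{proof}
We have $\frac d{dt}E(U)=-\int UV^2$ and $\frac d{dt}\int PU=\int(P_t+V^2)U$. Differentiating \eqref{Rchi} with Lemma \ref{lem:energy} and the continuity equation, we find
\[
\frac d{dt}R_\chi+\int\chi u(v-V)^2=\int\chi\,(uV^2-uvV+P_tw)+\int(\chi_xP-2\chi_xu_{xx}-\chi_{xx}u_x)\,uv .
\]
By \eqref{B}, applied to $u$ and to $U$,
\[
\int\chi Vuv=B_{\chi V}(w,w)+2B_V(U,w)+\int UV^2 .
\]
Since $U_x$ vanishes on $\partial I$, an integration by parts gives
\[
-2B_V(U,w)=\int_Iw\,(3PV_x+3U_xV_{xx}+UV_{xxx}).
\]
On $I$ the equation for $U$ gives
\[
P_t=-(UV)_{xxx}=-(V^2+3PV_x+3U_xV_{xx}+UV_{xxx}).
\]
So the terms linear in $w$ cancel on $I$, and
\begin{align*}
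\frac d{dt}R_\chi+\int\chi u(v-V)^2={}&-B_{\chi V}(w,w)+\int_{S^1\setminus I}\chi u\,(V^2+P_t)\\
&+B_{\chi_xP}(u,u)-\int(2\chi_xu_{xx}+\chi_{xx}u_x)\,uv .
\end{align*}
Off $I$ we have $w=u\le C$ and $P\ge c$. The inequality follows.
\end{proof}

For an interval $I$ and $h>0$, let $I^{+h}$ and $I^{-h}$ be obtained by moving both ends outwards, respectively inwards, by $h$. For an interval $\Omega\supset I(t)$ put
\[
\cR(t;\Omega)=\int_\Omega w_x^2+\int_{\Omega\setminus I(t)}u,\qquad\cD(t;\Omega)=\int_\Omega u(v-V)^2 .
\]

\begin{lemma}[Localization.]\label{lem:loc}
Let $U$ be a droplet solution on $[t_1,T]$, where $T\le1$. Let $\Omega$ be an interval containing every $I(t)$, such that $\Omega^{+3\ell}$ has length less than $1$. Suppose that both components of $\Omega^{+3\ell}\setminus\Omega$ satisfy \eqref{thin} on $[t_1,T]$, with $\mu\le C$. Then
\[
\sup_{t_1\le t\le T}\cR(t;\Omega)+\int_{t_1}^T\cD(t;\Omega)\,dt\le C\,\cR(t_1;\Omega^{+3\ell})+C\ell^{-11}(T-t_1)^{1/6}\mu^{7/6}.
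\]
\end{lemma}

\begin{proof}
Take $\chi=1$ on $\Omega^{+\ell}$, supported in $\Omega^{+2\ell}$, with $\|\chi_x\|_{C^3}\le C\ell^{-4}$. At each time $w=u\le\mu/\ell$ at some point of $\Omega^{+\ell}\setminus\Omega$. Hence $\int_Iw^2\le CR_\chi+C\mu^2\ell^{-2}$. Now apply Lemmas \ref{lem:rel} and \ref{lem:thin} and Gronwall's inequality.
\end{proof}

\begin{theorem}[Well-posedness at droplets.]\label{thm:wp}
Let $U_0$ be a finite sum of smooth droplets with disjoint closed supports. There are $T_0>0$ and a sum $U$ of droplet solutions on $[0,T_0]$ with $U(0)=U_0$. Every solution $u$ on $[0,T]$, $T\le T_0$, with $\|u_0\|_{H^1}\le K$ satisfies
\[
\sup_{0\le t\le T}\|u(t)-U(t)\|_{H^1}^2\le C\|u_0-U_0\|_{H^1}.
\]
In particular $U$ is the only solution with initial datum $U_0$.
\end{theorem}

\begin{proof}
Evolve each droplet by Lemma \ref{lem:exist}, for a time so short that the supports stay separated. Take $\chi=1$. The dry set of $U$ has measure at least $c$, so $w=u\le CR_1$ at one of its points. Since $R_1\le C$, this gives $\|w\|_{H^1}^2\le CR_1$. Lemma \ref{lem:rel} yields $R_1(t)\le CR_1(0)\le C\|u_0-U_0\|_{H^1}$.
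\end{proof}

When $U$ has mass one, it is a gradient flow in the subdifferential sense of \cite{K}. Indeed, $R_1\ge0$ shows that for every probability density $\nu\in H^1$, with optimal map $T_U^\nu$,
\[
E(\nu)-E(U)\ge-\int P\,(\nu-U)\ge-\int V\,(T_U^\nu-Id)\,U-CW_2^2(U,\nu).
\]
This says that $-V\in\partial E(U)$.

\section{Finite-time rupture}

Throughout this section $U_0$ is a receding droplet, and $u$ is a solution on $[0,T]$ with $T\le1$.

\subsection{Improving an approximation}

\begin{definition}[$\mu$-approximation.]
A droplet solution $U$ on $[t_0,T]$, with parameters in $\cK$, is a $\mu$-approximation of $u$ from time $t_0$ if
\[
\sup_{t_0\le t\le T}\cR(t;I(t_0))+\int_{t_0}^T\cD(t;I(t_0))\,dt\le\mu .
\]
\end{definition}

In the next three lemmas $U$ is such an approximation, $\mu$ is sufficiently small in terms of $U_0$ and $K$, and
\[
\theta=10^{-3},\qquad\lambda=\mu^\theta,\qquad\ell=\lambda^2,\qquad d=\mu^{9/10}.
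\]
We assume $t_0+2\lambda\le T$, and write $\Omega=I(t_0)$ and $\cD=\cD(t;\Omega)$. By \eqref{recede}, $\Omega\supset I(t)^{+c\lambda}$ for $t\ge t_0+\lambda$. Since $V$ is bounded, subintervals of $\Omega\setminus I(t)$ satisfy \eqref{thin} with $C\mu$ in place of $\mu$.

The first lemma concerns a fixed time. Its main point is that the force $\sigma(s_\pm)$, with which the droplet pulls the film, is much smaller than $\mu$.

\begin{lemma}[The foot of the droplet.]\label{lem:foot}
Let $t\ge t_0+\lambda$ and $I=I(t)$. Then
\begin{equation}\label{sup}
|w|\le C\mu^{1/2}\ \text{ on }\Omega,\qquad u\le C\mu^{2/3}\ \text{ on }\Omega\setminus I^{-\mu^{1/3}} .
\end{equation}
If $u(t)$ is admissible, then
\begin{equation}\label{crude}
|\sigma(s_\pm)|\le C\big(\mu/\lambda+\sqrt{\mu\cD}\big).
\end{equation}
If in addition $\cD\le d$, then for $\varrho=C_1\sqrt d$, with a suitable constant $C_1$,
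\begin{gather}
\|w\|_{H^2(I^{-\varrho})}^2\le C(\mu+\cD),\qquad|w|\le Cd\ \text{ on }\partial I^{-\varrho},\label{foot1}\\
\sigma(s_\pm)\le C\mu^{121/120},\qquad\int_{I^{+4\ell}\setminus I^{-\varrho}}w_x^2\le C\mu^{121/120}.\label{foot2}
\end{gather}
\end{lemma}

\begin{proof}
We treat the left end, and translate so that $s_-=0$. The left component of $\Omega\setminus I$ is $(-L,0]$, with $L\ge c\lambda$.

\emph{Step 1: first bounds.} Averaging over intervals of length $\mu^{1/3}$ gives $u\le2\mu^{2/3}$ on $(-L,0]$. Hence $|w(x)|\le2\mu^{2/3}+\sqrt{\mu x}$ on $I$, which proves \eqref{sup}. Put $x_1=C_2\mu^{1/3}$ with $C_2$ large. Then
\[
U/2\le u\le2U\ \text{ on }I^{-x_1},\qquad u\le C\mu^{2/3}\ \text{ on }(-L,x_1],\qquad\int_{-L}^{x_1}u\le C\mu .
\]
Since $\sigma_x=u(v-V)+uV$, the oscillation of $\sigma$ on $(-L,x_1]$ is at most $C(\sqrt{\mu\cD}+\mu)$. By Lemma \ref{lem:stress}, the average of $\sigma$ against a smooth bump of width $c\lambda$ in $(-L,0)$ is $O(\mu/\lambda+\mu^{5/3}/\lambda^3)=O(\mu/\lambda)$. So the bound \eqref{crude} holds on all of $(-L,x_1]$. From now on $\cD\le d$, and therefore $|\sigma|\le d$ on this interval.

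\emph{Step 2: the interior.} Let $b=P(0)\ge c$, and choose a small $a>0$, uniformly on $\cK$, with $|P-b|\le b/10$ on $[-a,a]$. On $I^{-x_1}$ we have $v-V=w_{xxx}$. Therefore
\begin{equation}\label{bulk}
\|w\|_{H^3(I^{-a/2})}^2+\int_{x_1}^ax^2w_{xxx}^2\le C(\mu+\cD).
\end{equation}
It follows that $|w_{xx}|\le C\sqrt{d/x_1}=o(1)$ on $[x_1,a]$, as $\mu\to0$. In particular $|u_{xx}(x_1)-b|\le b/5$.

\emph{Step 3: descent to the foot.} Note that $u(x_1)\ge c\mu^{2/3}>d^{3/2}$. Let $x_*$ be the smallest point of $[-\mu^{1/4},x_1]$ such that
\[
u\ge d^{3/2}\quad\text{and}\quad|u_{xx}-b|\le b/2\qquad\text{on }[x_*,x_1].
\]
If $x_m$ minimizes $u$ on this interval, then $u\ge d^{3/2}+\frac b4(x-x_m)^2$ there. This has two consequences. First, the mass bound gives $x_1-x_*\le C\mu^{1/3}$, so $x_*>-\mu^{1/4}$. Second, $\int_{x_*}^{x_1}u^{-1}\le Cd^{-3/4}$, and so
\[
\int_{x_*}^{x_1}|u_{xxx}|\le\cD^{1/2}\Big(\int_{x_*}^{x_1}u^{-1}\Big)^{1/2}+C\mu^{1/3}=o(1).
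\]
Hence $|u_{xx}(x_*)-b|\le b/4$, and the minimality of $x_*$ forces $u(x_*)=d^{3/2}$. Thus $x_m=x_*$. Using $|\sigma(x_*)|\le d$ in the last bound below, we obtain
\begin{equation}\label{xstar}
u\ge c(x-x_*)^2\ \text{ on }[x_*,a],\qquad\sigma(x_*)\le Cd^{3/2},\qquad u_x(x_*)^2\le Cd .
\end{equation}

\emph{Step 4: location of the foot.} Continue $U$ to the left of $0$ as the $C^2$ function $\tilde U$ with $\tilde U_{xx}=P$, and put $\tilde w=u-\tilde U$. Then $\tilde w_{xxx}=v-V$ on $[x_*,a]$. Hardy's inequality, \eqref{bulk} and \eqref{xstar} give
\[
\int_{x_*}^a\tilde w_{xx}^2\le C\tilde w_{xx}(a)^2+4\int_{x_*}^a(x-x_*)^2(v-V)^2\le C(\mu+\cD).
\]
Together with \eqref{bulk}, this shows $\|\tilde w\|_{H^2(x_*,a)}^2\le C(\mu+\cD)$. In particular $|\tilde w_x|\le C\sqrt d$ on $[x_*,a]$, and
\[
c|x_*|\le|\tilde U_x(x_*)|\le|u_x(x_*)|+|\tilde w_x(x_*)|\le C\sqrt d .
\]
Choose $C_1$ so that $|x_*|\le\varrho$. On $[x_*,2\varrho]$ we have $|u_x|\le C\sqrt d$, and hence $u\le Cd$. This proves \eqref{foot1}.

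\emph{Step 5: the force and the energy of the film.} By \eqref{sup}, the mass between $x_*$ and $0$ is at most $C\varrho\mu^{2/3}=C\mu^{67/60}$. Therefore
\[
\sigma(0)\le\sigma(x_*)+C(\mu^{67/60}d)^{1/2}+C\mu^{67/60}\le C\mu^{121/120}.
\]
Finally, use Lemma \ref{lem:bernis} with a cutoff $\zeta$ equal to $1$ on $[-4\ell,\varrho]$ and supported in $[-5\ell,2\varrho]$. Here
\[
\cB\le C\big(d+\ell^{-6}\mu^{7/3}+\varrho^{-5}d^3\big)\le C\sqrt d .
\]
Consequently
\[
\int_{-4\ell}^\varrho u_x^2\le C\cB^{1/3}\Big(\int_{-4\ell}^\varrho u^{3/2}\Big)^{2/3}\le Cd^{1/6}\mu^{8/9}=C\mu^{187/180}.
\]
Since $\int_0^\varrho U_x^2\le C\varrho^3$, this completes the proof of \eqref{foot2}.
\end{proof}

The next lemma is where we make essential use of the motion of the edges.

\begin{lemma}[The film is left behind.]\label{lem:behind}
There is a time $t_1\in[t_0+\lambda,t_0+2\lambda]$ at which $u$ is admissible and
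\[
\cD\le C\mu/\lambda,\qquad\int_{I^{+4\ell}\setminus I}u\le C\lambda\mu .
\]
\end{lemma}

\begin{proof}
All time integrals are over $[t_0+\lambda,t_0+2\lambda]$. Write $s=s_-(t)$, so that $s\ge s_-(t_0)+c\lambda$. Let $\Psi$ vanish on $(-\infty,0]$ and be smooth and nondecreasing on $[0,\infty)$, with $\Psi(y)=y$ on $[0,4]$ and $\Psi$ constant on $[5,\infty)$. Let $\xi(x)$ increase smoothly from $0$ at $s_-(t_0)+c\lambda/4$ to $1$ at $s_-(t_0)+c\lambda/2$. We use the Lipschitz test function
\[
\psi(x,t)=\ell\,\xi(x)\,\Psi\big((s(t)-x)/\ell\big).
\]
It is supported in the left component of $\Omega\setminus I(t)$, and $0\le\int\psi u\le C\ell\mu$. By \eqref{recede}, $\psi_t\ge0$ everywhere and $\psi_t\ge c$ on $(s-4\ell,s)$. Since $uv=\sigma_x$ and $\psi_x(s-)=-1$,
\[
\frac d{dt}\int\psi u=\int\psi_tu-\sigma(s)-\int_{x<s}\psi_{xx}\sigma .
\]
Integration in time gives
\begin{equation}\label{virial}
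c\int\!\!\int_{s-4\ell}^su\,dx\,dt\le C\ell\mu+\int\sigma(s)\,dt+\int\!\!\int_{x<s}\psi_{xx}\sigma\,dx\,dt .
\end{equation}
On $\{x<s\}$ the function $\psi_{xx}$ is smooth, is $O(\ell^{-3})$ in $C^2$, and is supported at distance at least $\ell$ from the ends of $(s_-(t_0),s)$. By Lemmas \ref{lem:stress} and \ref{lem:thin}, the last term of \eqref{virial} is at most $C\ell^{-10}\mu^{7/6}$.

At times when $\cD\le d$ we have $\sigma(s)\le C\mu^{121/120}$, by \eqref{foot2}. At times when $\cD>d$, \eqref{crude} gives $\sigma(s)\le C\mu^{1/20}\cD$. Since $\int\cD\,dt\le\mu$, we obtain $\int\sigma(s)\,dt\le C\mu^{121/120}$.

Thus the right side of \eqref{virial} is at most $C\ell\mu=C\lambda^2\mu$. The same holds at the right end. As the time interval has length $\lambda$, Chebyshev's inequality provides $t_1$.
\end{proof}

What remains of the error at time $t_1$ is mostly a smooth perturbation of the droplet. We now absorb it.

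\begin{lemma}[A better droplet.]\label{lem:better}
Write $U=U[X,M]$ and $I=I(t_1)$ at the time $t_1$ of Lemma \ref{lem:behind}. There are $\hat X$ and $\hat M$ with
\[
\|\hat X-X\|_k+|\hat M-M|\le\mu^{2/5}
\]
such that $\hat U=U[\hat X,\hat M]$, with positivity set $\hat I\subset I^{+\ell}$, satisfies
\[
\int_{I^{+4\ell}}(u-\hat U)_x^2+\int_{I^{+4\ell}\setminus\hat I}u\le C\lambda\mu .
\]
\end{lemma}

\begin{proof}
Put $A=(\mu/\lambda)^{1/2}$ and $N=\lceil1/\lambda\rceil$, so that $N^{-2}A^2\le\lambda\mu$. At time $t_1$ we have $\cD\le CA^2\le d$, so all of Lemma \ref{lem:foot} applies.

Extend $w$ from $I^{-\varrho}$ to $I$ by its tangent lines. By \eqref{foot1}, the extension is $O(d)$ on $\partial I$. Subtracting an affine function of size $O(d)$, we obtain $w_1\in H^2(I)\cap H_0^1(I)$ with $\|w_1\|_{H^2}\le CA$. Let $w_2$ be the sum of the first $N$ terms of its sine series on $I$. Extend $w_1$ and $w_2$ by zero. Then $\|w_2\|_{C^4(\bar I)}\le CN^3A$, and \eqref{foot2} gives
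\begin{equation}\label{w2}
\int_{I^{+4\ell}}(w-w_2)_x^2\le C\big(\mu^{121/120}+\varrho A^2+d^2+N^{-2}A^2\big)\le C\lambda\mu .
\end{equation}

We next write $w_2$ as an infinitesimal displacement plus a change of mass. Put
\[
\epsilon=\frac{\int w_2}{\int U},\qquad W(x)=\int_{s_-}^x(\epsilon U-w_2),\qquad g_0=\frac WU .
\]
Both $W$ and $W_x$ vanish at $s_\pm$, while $U$ has nondegenerate double zeros there. Hence $|\epsilon|\le CA$, $\|g_0\|_{C^3(\bar I)}\le CN^3A$, and $w_2=\epsilon U-(Ug_0)_x$. Extend $g_0\circ X$ as a $C^3$ function and mollify it at scale $N^{-4}$. This gives a smooth $f$ on $[-1,1]$ with
\[
\|f-g_0\circ X\|_{C^2}\le CN^{-1}A,\qquad\|f\|_{C^k}\le CN^{4k}A .
\]
Since $k=24$ and $\theta=10^{-3}$, we have $N^{4k}A=o(\eta)$, where $\eta:=\mu^{2/5}$.

Set $\hat X=X+f$, $\hat M=(1+\epsilon)M$ and $g=f\circ X^{-1}$. Then $\hat X$ and $\hat M$ satisfy the stated bound, $\|g\|_{C^4}\le C\eta$, and
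\[
\hat U(x+g(x))=\frac{(1+\epsilon)U(x)}{1+g_x(x)}\qquad\text{for }x\in I .
\]
Differentiation and Taylor expansion give
\[
(\hat U-U)_x=\epsilon U_x-(Ug)_{xx}+O(\eta^2)\qquad\text{on }I\cap\hat I .
\]
The symmetric difference of $I$ and $\hat I$ has length $O(\eta)$. On it, $\hat U_x$, $U_x$ and $(Ug)_{xx}\mathbf 1_I$ are all $O(\eta)$. Therefore
\[
\int(\hat U-U-w_2)_x^2\le C\eta^3+C\|g-g_0\|_{C^2}^2\le C\lambda\mu .
\]
With \eqref{w2}, this bounds the first integral in the statement. For the second, Lemma \ref{lem:behind} and \eqref{sup} give the bound $C\lambda\mu+C\eta\mu^{2/3}\le C\lambda\mu$.
\end{proof}

\subsection{Formation of dry intervals}

\begin{theorem}[Detachment of a receding droplet.]\label{thm:rupture}
Let $U_0$ be a receding smooth droplet, let $\mathcal O$ be an open neighbourhood of its closed support, and let $K>0$. Put $p=2001$. There are $T_0,c>0$ with the following property. Let $0<T\le T_0$, and let $u$ be any solution on $[0,T]$ with
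\[
\|u_0\|_{H^1(S^1)}\le K,\qquad\|u_0-U_0\|_{H^1(\mathcal O)}\le T^p .
\]
Then there are a time $t_*\le T/2$ and a droplet solution $U_*$ on $[t_*,T]$, satisfying \eqref{recede}, such that
\[
u=U_*\qquad\text{on }I_*(t_*)\times[t_*,T].
\]
In particular, for $t_*<t\le T$ the function $u(t)$ vanishes identically on two intervals of length at least $c(t-t_*)$.
\end{theorem}

\begin{proof}
\emph{The first approximation.} Let $U_1$ be the droplet solution given by Lemma \ref{lem:exist} with data $(X_0,1)$ at time $0$. Put $n=6p$. Fix $\ell_0>0$ so small that the intervals $\Omega_i=I(0)^{+3(n-i)\ell_0}$, $0\le i\le n$, lie in $\mathcal O$ and have length less than $1$. Let
\[
m_i=\sup_{0\le t\le T}\cR(t;\Omega_i)+\int_0^T\cD(t;\Omega_i)\,dt .
\]
The energy identity gives $m_i\le C$. Both components of $\Omega_{i-1}\setminus\Omega_i$ satisfy \eqref{thin} with $Cm_{i-1}$ in place of $\mu$. Hence Lemma \ref{lem:loc} gives
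\[
m_i\le C\big(T^p+T^{1/6}m_{i-1}\big),
\]
where $C$ now depends also on $\mathcal O$. It follows that $m_n\le CT^p$. For small $T_0$, therefore, $U_1$ is a $\mu_1$-approximation from time $\tau_1=0$, with $\mu_1=T^{p-1}$.

\emph{The iteration.} Put $\mu_{j+1}=\mu_j^{1+\theta/2}$, $\lambda_j=\mu_j^\theta$ and $\ell_j=\lambda_j^2$. Then $\lambda_1=T^2$. For small $T_0$ we have $\lambda_{j+1}\le\lambda_j/2$ and
\begin{equation}\label{sums}
\sum_j2\lambda_j\le\frac T2,\qquad\sum_j\mu_j^{2/5}\le\frac12,\qquad C_0T+3r\sum_j\mu_j^{2/5}\le r^2 .
\end{equation}
We construct $\mu_j$-approximations $U_j=U[X_j,M_j]$ from times $\tau_j\le\sum_{i<j}2\lambda_i$, such that
\begin{equation}\label{induction}
\|X_j(t)-X_0\|_k^2\le C_0t+3r\sum_{i<j}\mu_i^{2/5},\qquad|M_j-1|\le\sum_{i<j}\mu_i^{2/5}.
\end{equation}
Given $U_j$, Lemmas \ref{lem:behind} and \ref{lem:better} provide a time $\tau_{j+1}\in[\tau_j+\lambda_j,\tau_j+2\lambda_j]$ and new data $(\hat X,\hat M)$. Passing from $X_j(\tau_{j+1})$ to $\hat X$ increases the squared distance to $X_0$ by at most $3r\mu_j^{2/5}$. By \eqref{sums}, Lemma \ref{lem:exist} gives a droplet solution $U_{j+1}$ on $[\tau_{j+1},T]$ with these data, and \eqref{induction} holds for it.

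Apply Lemma \ref{lem:loc} to $U_{j+1}$, with $\ell=\ell_j$ and $\Omega=I_j(\tau_{j+1})^{+\ell_j}$. This interval contains $I_{j+1}(t)$ for all $t\ge\tau_{j+1}$. For these times $\Omega^{+3\ell_j}\setminus\Omega$ lies in $I_j(\tau_j)\setminus I_j(t)$. So it satisfies \eqref{thin} with $C\mu_j$, because $U_j$ is a $\mu_j$-approximation up to time $T$. Using Lemma \ref{lem:better} for the initial term, we obtain, relative to $U_{j+1}$,
\[
\sup_{\tau_{j+1}\le t\le T}\cR(t;\Omega)+\int_{\tau_{j+1}}^T\cD(t;\Omega)\,dt\le C\lambda_j\mu_j+C\ell_j^{-11}\mu_j^{7/6}\le C\mu_j^{1+\theta}\le\mu_{j+1}.
\]
The constants do not depend on $j$, since all the parameters lie in $\cK$. This completes the induction.

\emph{The limit.} The times $\tau_j$ increase to some $t_*\le T/2$. On $[t_*,T]$ the maps $X_j$ are bounded in $\cH^k$, and their time derivatives are bounded in $\cH^{k-4}$. Along a subsequence, $M_j\to M_*$ and $X_j\to X_*$ in $C([t_*,T];\cH^{k-1})$. The limit solves \eqref{lag} and defines a droplet solution $U_*$ satisfying \eqref{recede}. Moreover $U_j\to U_*$ uniformly. Since $t_*\ge\tau_j+\lambda_j$, estimate \eqref{sup} gives
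\[
|u-U_j|\le C\mu_j^{1/2}\qquad\text{on }I_j(t_*)\times[t_*,T].
\]
Letting $j\to\infty$ shows that $u=U_*$ on $I_*(t_*)\times[t_*,T]$. The two dry intervals are the components of $I_*(t_*)\setminus I_*(t)$.
\end{proof}

\begin{corollary}[Finite-time rupture.]\label{cor:rupture}
For small $\varepsilon>0$, every solution of \eqref{TF} with the positive datum \eqref{example} vanishes on an interval at time $(2\varepsilon)^{1/p}$. The same is true for all data in an $H^1$-neighbourhood of \eqref{example}, which contains positive trigonometric polynomials. In particular, the positive gradient flow of \cite{K} starting from any of these data, normalized to mass one, cannot be continued as a positive solution for all time.
\end{corollary}

\begin{proof}
The polynomial $(1-y^2)^2(2-y^2)=2-5y^2+4y^4-y^6$ has double zeros at $y=\pm1$. Its second derivative there is $8$, and its third derivative is $\mp24$. So $U_0(x)=(1-16x^2)_+^2(2-16x^2)$ is a receding droplet. Apply Theorem \ref{thm:rupture} with $\mathcal O=S^1$ and $T^p=2\varepsilon$.
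\end{proof}

\begin{corollary}[The role of positivity.]\label{cor:sharp}
Let $g\in H^1(S^1)$ be nonnegative.
\begin{enumerate}
\item[(i)] If $g>0$, then all solutions with data in some $H^1$-neighbourhood of $g$ stay positive for a common time.
\item[(ii)] If $g$ has a zero, then for each $\tau>0$ every $H^1$-neighbourhood of $g$ contains a nonempty open set of positive data all of whose solutions have a dry interval before time $\tau$.
\end{enumerate}
For each $\tau>0$, the smooth positive probability densities that rupture before time $\tau$ are dense in $(\mathcal P_2(S^1),W_2)$.
\end{corollary}

\begin{proof}
The equation gives $\|u(t)-u_0\|_{H^{-1}}\le Ct^{1/2}$. Interpolation with the $H^1$ bound gives $\|u(t)-u_0\|_\infty\le Ct^{1/8}$, and (i) follows.

Suppose $g(x_0)=0$. The functions $(g-\delta)_+$ tend to $g$ in $H^1$ as $\delta\to0$, and each vanishes on an interval $\mathcal O$ around $x_0$. Regard the droplet $U_0$ of the previous proof as a compactly supported function on $\R$. For small $h$, the function $hU_0((x-x_0)/h)$ is a receding droplet supported in $\mathcal O$, with $H^1$ norm $O(h^{1/2})$. Fix $\delta$ and $h$ small. Theorem \ref{thm:rupture}, with a small $T<\tau$, then applies to all data close to
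\[
(g-\delta)_++hU_0\big((x-x_0)/h\big)+\varepsilon,
\]
provided $\varepsilon>0$ is small enough. This proves (ii).

Finally, probability densities in $H^1$ with a zero are dense in $\mathcal P_2(S^1)$. The nearby data from (ii) can be taken smooth, and can be normalized by the scaling $a\,u(x,at)$ with $a$ close to $1$.
\end{proof}

\noindent\textbf{Remarks.} We have not proved that the zero contact angle condition selects a unique solution for all data and all times, and that question remains open. In the setting of Theorem \ref{thm:rupture}, the detached droplet is classical after time $t_*$, but we make no claim about uniqueness of the film that it leaves behind. The theorem does not describe the profile at the first zero, which may occur before $t_*$, and the exponent $p$ has not been optimized. The cancellation in Lemma \ref{lem:rel} uses the linear mobility, so the argument as given does not cover exponents $n>1$.

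\end{document}
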